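# Size-minimizing currents in ℝ³: existence for smooth curves, nonexistence for a rectifiable curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth closed curve in $\mathbb R^3$ bounds an integral current of least size, that is, of least area counted without multiplicity. We prove this for all Ahlfors regular boundaries. We also construct a Jordan curve of finite length that bounds no such current.

## 1. Introduction

We identify an integer rectifiable 2-current in $\mathbb R^3$ with a vector measure $T=m\,\nu\,\mathcal H^2\llcorner E$. Here $E$ is rectifiable, $\nu$ is a unit normal, and $m$ is a positive integer multiplicity. The boundary operator becomes the curl. The *mass* and *size* of $T$ are
$$\mathbf M(T)=\int_E m\,d\mathcal H^2,\qquad \mathbf S(T)=\mathcal H^2(E).$$
A *filling* of an integral 1-cycle $Z$ is such a current with finite mass and $\partial T=Z$.

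Size was introduced by Almgren [Al]. Unlike mass minimizers, size minimizers can have the triple junctions of soap films. Their existence is a long-standing problem, because a bound on size gives no bound on mass and the Federer–Fleming compactness theorem does not apply.

### Previous results

- Morgan [Mo] proved existence in codimension one when the boundary is a smooth submanifold of the boundary of a convex body.
- De Pauw and Hardt [DH] solved approximating problems between size and mass. De Pauw [DP] solved a homological problem for sets that has the same infimum as the size problem.
- Least-area spanning sets exist in great generality [HP, DGM, MNR]. Tissot [Ti] recently extended Brakke's covering-space construction [Br] to infinite normal covers. Bellettini, Marziani and Scala [BMS] obtained jump-minimizing liftings of circle-valued maps in $GSBV$.

The results in the last two items do not produce an integrable multiplicity. David [D1], [D2, §§2.5–2.6] records that the existence of a size minimizer is open even for a smooth closed curve in $\mathbb R^3$. De Lellis and Glaudo [DG] have classified the minimizing cones that contain a boundary line, but the structure of a film near its boundary is still not fully known.

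### New results

**Theorem A.** *Let $\Gamma\subset\mathbb R^3$ be compact and connected, with $\mathcal H^1(\Gamma\cap B_r(x))\le\Lambda r$ for all $x$ and $r$. Let $Z$ be an integral 1-cycle with $\|Z\|\le q\,\mathcal H^1\llcorner\Gamma$. Then $Z$ has a filling of least size. Every such filling $T$ has compact support and satisfies*
$$\mathbf M(T)\le C(\Lambda,q)\,(\operatorname{diam}\Gamma)^2 .$$

The set $\Gamma$ may be larger than $\operatorname{spt}Z$. So the theorem covers every finite integer combination of closed $C^1$ immersed curves, polygons and chord-arc curves, however knotted or linked.

**Theorem B.** *There is a Jordan curve of finite length in $\mathbb R^3$ that has no filling of least size. Along every size-minimizing sequence of fillings, the mass tends to infinity.*

Higher dimensions and codimensions are not treated here.

### Method

We start from the idea of Maggi, Novack and Restrepo [MNR] that spanning can be expressed through partitions into sets of finite perimeter. Non-closed sets then become competitors, including the carriers of currents and the interfaces obtained by relabelling cells.

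This gives a minimizer with an integer multiplicity that is not yet known to be integrable. Let $A_k$ be the area on which it equals $k$. We prove
$$\sum_k\sqrt{A_k}\le C\qquad\text{and}\qquad \sup_k\,k\sqrt{A_k}\le C. \tag{1}$$
Together these bound the mass $\sum_k kA_k$. No boundary regularity theory is needed.

We use standard facts on $BV$ functions, currents and varifolds from [AFP, Si].

## 2. Minimal partitions

For a measurable function $f$, let $K_f$ be the Borel set of points where $f$ has no finite approximate limit.

Let $U$ be a ball and let $w:U\to\mathbb Z$ satisfy $\mathcal H^2(K_w)<\infty$. By Federer's criterion, the sets $\{w=k\}$ have finite perimeter. No point lies on three of their reduced boundaries, so they form a Caccioppoli partition. By [AFP, Theorem 4.17], almost every point of $K_w$ lies on exactly two of these reduced boundaries.

Call $w$ *minimal* if $\mathcal H^2(K_w)\le\mathcal H^2(K_{w'})$ for every integer-valued $w'$ that equals $w$ outside a compact subset of $U$. Then $K_w$ defines a stationary varifold of multiplicity one. By the monotonicity formula, its support $K$ differs from $K_w$ by an $\mathcal H^2$-null set. We take $w$ to be locally constant on $U\setminus K$ and count only its values there.

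For $B_r(x)\subset U$, filling the ball with one label and using monotonicity give, respectively,
$$\mathcal H^2(K\cap B_r(x))\le4\pi r^2,\qquad \mathcal H^2(K\cap B_r(x))\ge\pi r^2\quad\text{if }x\in K. \tag{2}$$

A *junction point* is a point such that $w$ takes at least three values in each of its neighbourhoods. Near any other point, $K$ is the boundary of a perimeter minimizer in $\mathbb R^3$, hence a smooth minimal surface.

Lemmas 1 and 2(a) are of a known type; see [TC] and [LT]. We include proofs.

**Lemma 1.** *For each $M\ge1$ there is $\varepsilon_M>0$ with the following property. Let $w$ be minimal in $B_1$, let $A\subset\mathbb Z$ have $M$ elements, and suppose that $W=\{w\notin A\}$ has volume at most $\varepsilon_M$. Then $|W\cap B_{1/2}|=0$.*

*Proof.* Put $f(r)=|W\cap B_r|$. For some $a\in A$, the interface between $W$ and $\{w=a\}$ in $B_r$ has area at least $P(W;B_r)/M$, where $P$ denotes perimeter. Relabel $W\cap B_r$ as $a$. This removes that interface and, for almost every $r$, adds area at most $f'(r)$.

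Hence $P(W;B_r)\le Mf'(r)$, and the isoperimetric inequality gives $cf^{2/3}\le(M+1)f'$. If $f(1/2)>0$, integration gives $f(1)^{1/3}\ge c/(6M+6)$. ∎

**Lemma 2.** *There are absolute constants $N$ and $c_0>0$ such that the following hold for every $w$ minimal in $B_1$.*

*(a) The function $w$ takes at most $N$ values in $B_{1/2}$.*

*(b) If $0$ is a junction point, $|a|,|b|\le4$ and $|a\times b|\ge1$, then*
$$\int_K\big[((x-a)\cdot\nu)^2+((x-b)\cdot\nu)^2\big]\,d\mathcal H^2\ge c_0 .$$

*Proof.* Let $w_j$ be any sequence of minimal functions in $B_1$. By (2) and Allard's compactness theorem, we may assume that their varifolds $V_j$ converge to a stationary integral varifold $V$.

Fix $x\in B_1$ and a tangent cone $\mathbf C$ of $V$ at $x$, possibly zero. By [AA], $\mathbf C$ is a cone over a finite union of geodesic arcs. So $B_1\setminus\operatorname{spt}\mathbf C$ has a finite number $M$ of components.

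*Claim: there is $r>0$ such that $w_j$ takes at most $M$ values in $B_{r/2}(x)$ for all large $j$.*

Choose a compact connected set $G_i$ in each component so that $|B_1\setminus\bigcup G_i|<\varepsilon_M$. Choose $\delta>0$ so that the closed $\delta$-neighbourhood $G$ of $\bigcup G_i$ lies in $B_1\setminus\operatorname{spt}\mathbf C$.

For a suitable small $r$, the rescaling of $V$ by $y\mapsto(y-x)/r$ gives $G$ mass less than $\pi\delta^2$. The same holds for $V_j$ when $j$ is large. By (2), the support of the rescaled $V_j$ misses each $G_i$. Thus $w_j(x+r\,\cdot)$ is constant on each $G_i$, and Lemma 1 proves the claim.

If (a) fails, choose $w_j$ with at least $j$ values in $B_{1/2}$. Covering $\overline B_{1/2}$ by finitely many balls from the claim gives a contradiction.

If (b) fails, choose $w_j$, $a_j\to a$ and $b_j\to b$ for which the integral tends to zero. Then $(x-a)\cdot\nu=(x-b)\cdot\nu=0$ holds $V$-almost everywhere. A tangent cone at $0$ therefore satisfies $a\cdot\nu=b\cdot\nu=0$, so all its sectors lie in the plane spanned by $a$ and $b$. Hence $M\le2$. By the claim, $0$ is not a junction point of $w_j$ for large $j$, a contradiction. ∎

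## 3. The relaxed problem

In Sections 3–5 we normalize $\operatorname{diam}\Gamma=1$ and $0\in\Gamma$. Constants depend only on $\Lambda$ and $q$. Put
$$\Omega=\mathbb R^3\setminus\Gamma,\qquad d=\operatorname{dist}(\cdot,\Gamma),\qquad\mu=\mathcal H^1\llcorner\Gamma .$$

Connectedness gives $\mu(B_r(p))\ge r/2$ for $p\in\Gamma$ and $r\le1$. Consequently, for $s\le r\le1$, the set $\{d<s\}\cap B_r(p)$ is covered by $Cr/s$ balls of radius $2s$ centred on $\Gamma$. The whole set $\{d<s\}$ is covered by $C/s$ such balls.

Fix smooth cutoffs $0\le\zeta_\rho\le1$ that equal $1$ on $\{d\le\rho\}$, vanish on $\{d\ge2\rho\}$, and satisfy $|\nabla\zeta_\rho|\le C/\rho$.

Let $T_0$ be the cone over $Z$ with vertex $0$, so that $\mathbf M(T_0)\le C$. With $G=-1/(4\pi|x|)$, define the classical solid angle function and Biot–Savart field
$$\theta=\operatorname{div}(G*T_0),\qquad h=\operatorname{curl}(G*Z).$$
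Then $D\theta=T_0+h\,dx$. The field $h$ is smooth and curl-free in $\Omega$. It satisfies $|h|\le C/d$, and $|h|\le C|x|^{-2}$ for $|x|\ge2$. Summing over dyadic values of $d$ gives
$$\int_{B_r(p)}|h|\le Cr^2,\qquad\int_{\{d<r\}}|h|\le Cr\qquad(p\in\Gamma,\ r\le1). \tag{3}$$

If $Df$ is an integer rectifiable current on a connected open set, then $f$ is integer-valued up to an additive constant. Indeed, the $BV$ chain rule gives $De^{2\pi if}=0$. We use this fact several times.

A *phase* is a measurable function $u$ on $\Omega$ with $u-\theta\in\mathbb Z$ almost everywhere. On each simply connected open set $U\subset\Omega$ we can write
$$u=\phi+w,\qquad\nabla\phi=h,\qquad w:U\to\mathbb Z, \tag{4}$$
with $\phi$ smooth. Then $K_u\cap U=K_w$.

Every filling gives a phase. If $T$ is a filling, then $T-T_0$ is curl-free, so $T-T_0=Dv$ with $v\in BV_{\rm loc}(\mathbb R^3;\mathbb Z)$. The phase $u=\theta+v$ satisfies
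$$Du=T+h\,dx,\qquad\mathcal H^2(K_u)=\mathbf S(T). \tag{5}$$

We now recall the result of [MNR]. Let $\mathcal C$ be a family of smooth embedded loops in $\Omega$, closed under homotopy. A *tube* is a set $U=\Phi(S^1\times B_1^2)$, where $\Phi$ smoothly embeds the closed solid torus in $\Omega$ with core in $\mathcal C$. Its slices are $U[s]=\Phi(\{s\}\times B^2_1)$.

A Borel set $S\subset\Omega$ is *$\mathcal C$-spanning* if the following holds for every tube, almost every $s$, and $\mathcal H^2$-almost every $x\in U[s]$. There is a Borel partition $\{U_1,U_2\}$ of $U$ with
$$x\in\partial^eU_1\cap\partial^eU_2,\qquad \mathcal H^2\big((U\cap\partial^eU_1)\setminus(S\cup U[s])\big)=0,$$
where $\partial^e$ denotes the essential boundary.

**Theorem** ([MNR, Theorem 6.1]). *Suppose that some relatively closed subset of $\Omega$ of finite area meets every loop of $\mathcal C$. Then there is a relatively closed set $K_*$ that meets every loop of $\mathcal C$ and has least area among all Borel $\mathcal C$-spanning sets.*

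**Lemma 3.** *Some phase minimizes $\mathcal H^2(K_u)$ among all phases.*

*Proof.* Let $\mathcal C$ consist of the embedded loops with $\oint h\ne0$. The cone over $\Gamma$ is closed and has finite area. It meets all these loops, because $h=\nabla\theta$ on its complement. So $K_*$ exists.

Let $u$ be a phase with $\mathcal H^2(K_u)<\infty$. We show that $K_u$ is $\mathcal C$-spanning. Given a tube $U$, almost every slice satisfies $\mathcal H^2(K_u\cap U[s])=0$. Use (4) on the simply connected set $U\setminus U[s]$. The two traces of $\phi$ on $U[s]$ differ by $\oint h\ne0$. So at each $x\in U[s]\setminus K_u$, the function $w$ has two different one-sided approximate limits. If $k$ is one of them, then $U_1=\{w=k\}$ and $U_2=U\setminus U_1$ form the required partition. Hence $\mathcal H^2(K_*)\le\mathcal H^2(K_u)$.

Conversely, every loop in the open set $\Omega\setminus K_*$ can be perturbed to an embedded one, so $h$ has no periods there. On each component choose a potential $u$ of $h$. Since $D(\theta-u)=T_0$ there, we can choose the additive constant so that $u-\theta\in\mathbb Z$. This phase has $K_u\subset K_*$. ∎

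From now on, $u$ is any minimizing phase. In every ball contained in $\Omega$, the function $w$ in (4) is minimal.

Let $K$ be the support of $\mathcal H^2\llcorner K_u$ in $\Omega$, and let $J\subset K$ be the set of junction points. Then $K$ is stationary in $\Omega$, and $u$ is smooth on $\Omega\setminus K$ with $\nabla u=h$. Since $\mathcal H^2(K)\le\mathbf S(T_0)\le C$, (2) gives $d\le C$ on $K$. In particular $K\cup\Gamma$ is compact.

At almost every point of $K$, the phase has one-sided approximate limits $u^-<u^+$ that differ by an integer. For $k\ge1$ put
$$F_k=\{x\in K:u^+-u^-=k\},\qquad A_k=\mathcal H^2(F_k).$$

## 4. Covering the junction set

**Lemma 4.** *For $p\in\Gamma$ and $r>0$,*
$$\mathcal H^2(K\cap B_r(p))\le Cr^2,\qquad\mathcal H^2(K\cap\{d<r\})\le Cr .$$

*Proof.* We may assume $r\le1$. The map $g=e^{2\pi i\theta}$ is smooth on $\Omega$, since locally it equals $e^{2\pi i\phi}$. By the coarea formula and (3), some level set $\{g=e^{2\pi it}\}$ has area at most $Cr^2$ in $B_r(p)$.

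Replace $u$ in that ball by the phase with values in $[t,t+1)$. In the closed ball, the new discontinuities lie on this level set and on the sphere. Minimality gives the first bound. The second follows by covering. ∎

A connected Ahlfors 1-regular set is uniformly rectifiable. We use two standard consequences [DS, Part I, Chapters 1–2], with constants depending only on $\Lambda$.

**(R)** The truncated Riesz transforms $f\mapsto\int_{|x-p|>\varepsilon}\frac{x-p}{|x-p|^2}f(p)\,d\mu(p)$ are bounded on $L^2(\mu)$, uniformly in $\varepsilon$.

**(F)** Call $(p,s)\in\Gamma\times(0,1]$ *flat* if there is a line $L$ such that $\Gamma\cap B_s(p)$ lies within $s/1000$ of $L$, and $L\cap B_s(p)$ lies within $s/1000$ of $\Gamma$. The non-flat pairs have measure at most $C$ for $d\mu(p)\,ds/s$. This is the bilateral weak geometric lemma.

**Lemma 5.** *We have*
$$\int_\Gamma\int_K\frac{((x-p)\cdot\nu(x))^2}{|x-p|^4}\,d\mathcal H^2(x)\,d\mu(p)\le C .$$

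*Proof.* Let $X$ be a smooth vector field with bounded gradient. Since $K$ is bounded and stationary in $\Omega$,
$$\int_K\operatorname{div}_KX=\int_K\operatorname{div}_K(\zeta_\rho X).$$
Let $\{p_i\}$ be a maximal $\rho$-separated subset of $\Gamma$. By Lemma 4, the absolute value of the right side is at most
$$C\rho\sum_i|X(p_i)|+C\rho\|\nabla X\|_\infty\le C\int|X|\,d\mu+C\rho\|\nabla X\|_\infty .$$
Letting $\rho\to0$ gives
$$\Big|\int_K\operatorname{div}_KX\Big|\le C\int|X|\,d\mu. \tag{6}$$

Apply this to the following average of the fields used in the monotonicity formula:
$$X_\varepsilon(x)=\int_\Gamma\frac{x-p}{|x-p|^2+\varepsilon^2}\,d\mu(p).$$
By the upper density bound on $\mu$, this field differs from the truncated Riesz transform of $1$ by at most $C$. So (R) gives $\int|X_\varepsilon|\,d\mu\le C$. On the other hand,
$$\operatorname{div}_KX_\varepsilon(x)=2\int_\Gamma\frac{\varepsilon^2+((x-p)\cdot\nu)^2}{(|x-p|^2+\varepsilon^2)^2}\,d\mu(p).$$
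The lemma follows from (6) and Fatou's lemma. ∎

**Lemma 6.** *There is a countable set $Y\subset J$ such that*
$$J\subset\bigcup_{z\in Y}B_{d(z)/20}(z),\qquad\sum_{z\in Y}d(z)\le C .$$

*Proof.* Let $Y$ be the set of centres of a maximal disjoint family of balls $B_{d(z)/100}(z)$ with $z\in J$. Maximality gives the covering. By disjointness, the balls $B_{d(z)/2}(z)$ have bounded overlap, and at most $C$ centres have $d(z)>1/20$.

For each remaining $z$, put $r=d(z)$, choose a nearest point $p_z\in\Gamma$, and set
$$I_z=(\Gamma\cap B_r(p_z))\times[10r,20r].$$
These sets have bounded overlap, and $I_z$ has measure at least $cr$ for $d\mu\,ds/s$. By (F), the centres for which $I_z$ contains no flat pair contribute at most $C$ to the sum.

Suppose now that $I_z$ contains a flat pair, with line $L$ of unit direction $e$. Let $z'$ be the projection of $z$ onto $L$. Flatness gives $0.98r\le|z-z'|\le1.02r$. It also gives points $p_\pm\in\Gamma$ within $r/50$ of $z'\pm re$. For all $a\in B_{r/50}(p_+)$ and $b\in B_{r/50}(p_-)$ we then have
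$$|a-z|,\ |b-z|\le2r,\qquad|(a-z)\times(b-z)|\ge r^2 .$$
Lemma 2(b), rescaled to $B_{r/2}(z)$, yields
$$\int_{K\cap B_{r/2}(z)}\big[((x-a)\cdot\nu)^2+((x-b)\cdot\nu)^2\big]\,d\mathcal H^2\ge cr^4 .$$
Average over $a$ and $b$ with respect to $\mu$. Both small balls have $\mu$-measure at least $r/100$, and $|x-a|,|x-b|\le3r$. Therefore
$$\int_\Gamma\int_{K\cap B_{r/2}(z)}\frac{((x-p)\cdot\nu)^2}{|x-p|^4}\,d\mathcal H^2\,d\mu\ge cr .$$
Sum over $z$ and use Lemma 5. ∎

## 5. The mass bound

**Proposition 7.** $\sum_k\sqrt{A_k}\le C$.

*Proof.* For $z\in Y$ let $B^z=B_{d(z)/10}(z)$. Choose a radial function $0\le\psi_z\le1$ that vanishes on $B_{d(z)/20}(z)$, equals $1$ outside $B^z$, and is $20/d(z)$-Lipschitz. Put
$$\psi=(1-\zeta_\rho)\inf_{z\in Y}\psi_z,$$
where the infimum is $1$ if $Y$ is empty. Only finitely many $B^z$ meet $\{d\ge\rho\}$, so $\psi$ is Lipschitz. It vanishes near $\Gamma\cup J$.

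Each $F_k\setminus J$ is a smooth minimal surface that is open and closed in $K\setminus J$. Thus $\psi$ has compact support on it. The Michael–Simon inequality [MS] gives
$$\Big(\int_{F_k}\psi^2\Big)^{1/2}\le C\int_{F_k}|\nabla^K\psi|$$
with an absolute constant. Sum over $k$ and use (2) and Lemmas 4 and 6:
$$\sum_k\Big(\int_{F_k}\psi^2\Big)^{1/2}\le\frac C\rho\,\mathcal H^2(K\cap\{d<2\rho\})+C\sum_{z\in Y}d(z)\le C .$$
Letting $\rho\to0$ gives $\sum_k\mathcal H^2(F_k\setminus\bigcup_zB^z)^{1/2}\le C$.

By Lemma 2(a), at most $N^2$ of the sets $F_k$ meet a given $B^z$. Hence $\sum_k\mathcal H^2(F_k\cap B^z)^{1/2}\le Cd(z)$. Subadditivity of the square root and Lemma 6 finish the proof. ∎

**Proposition 8.** $kA_k\le C\sqrt{A_k}$ *for every $k$.*

*Proof.* Assume $A_k>0$. For $t\in\mathbb R$ put
$$F_{k,t}=\{x\in F_k:u^-<t<u^+\},\qquad L_t=\{x\in\Omega\setminus K:u(x)=t\}.$$
Consider the phase $u-k\mathbf 1_{\{u>t\}}$. It has the approximate limit $u^-$ at every point of $F_{k,t}$, and it is continuous off $K\cup L_t$. Minimality gives
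$$\mathcal H^2(F_{k,t})\le\mathcal H^2(L_t). \tag{7}$$

Fix $0<\rho\le1$. We claim that the values of $u$ on $\{d\ge\rho\}\setminus K$ lie in a finite union of intervals $I$ with $|I|\le C/\rho$.

Outside a ball of radius $C$ containing $K\cup\Gamma$, the phase is smooth and has oscillation at most $C$, since $|h|\le C|x|^{-2}$. Summing over dyadic values of $d$, we can cover the rest of $\{d\ge\rho\}$ by $C/\rho$ balls $B_{d(x)/2}(x)$. On each of them $u=\phi+w$, where $\phi$ has oscillation at most $C$ and $w$ takes at most $N$ values. This proves the claim.

For $t\notin I$ we have $L_t\subset\{d<\rho\}$. Fubini's theorem, (7), the coarea formula and (3) give
$$kA_k=\int_{\mathbb R}\mathcal H^2(F_{k,t})\,dt\le A_k|I|+\int_{\{d<\rho\}}|h|\le C\Big(\frac{A_k}\rho+\rho\Big).$$
Take $\rho=\min(1,\sqrt{A_k})$ and recall that $A_k\le C$. ∎

**Proof of Theorem A.** Let $T=(u^+-u^-)\,\nu\,\mathcal H^2\llcorner K$, with $\nu$ pointing to the side of $u^+$. This is an integer rectifiable current with compact support. By Propositions 7 and 8,
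$$\mathbf M(T)=\sum_kkA_k\le C .$$
In $\Omega$ we have $Du=T+h\,dx$. We check that this identity holds across $\Gamma$.

Let $u_M$ be the truncation of $u$ at $\pm M$, and fix a ball $B$. The function $(1-\zeta_\rho)u_M$ has total variation in $B$ at most $\mathbf M(T)+\int_B|h|+CM\rho$. Letting $\rho\to0$ bounds $|Du_M|(B)$ independently of $M$.

A median of $u$ in $B$ is also a median of $u_M$ for large $M$. The Poincaré inequality and Fatou's lemma therefore give $u\in BV(B)$. Since $\mathcal H^2(\Gamma)=0$, we have $|Du|(\Gamma)=0$.

Thus $T-T_0=D(u-\theta)$ on $\mathbb R^3$, and so $\partial T=Z$. By (5) and the minimality of $u$, the filling $T$ has least size. Every other filling of least size gives a minimizing phase by (5), so the same estimates apply to it. ∎

## 6. A rectifiable curve with no size minimizer

We construct polygonal cycles of length $O(s^3\log s)$ whose size minimizers have mass at least $cs^7$. The minimizer is forced to follow the walls of a long tube. The tube passes about $s^2$ times through a loop of multiplicity $s^2$, and the multiplicity on its walls grows by $s^2$ at each passage.

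Constants in this section are absolute.

### 6.1. A lattice model

Tile $\mathbb R^3$ by unit cubes centred at the points of $\mathbb Z^3$. An oriented edge $e=(p,p')$ of the graph $\mathbb Z^3$ corresponds to the common face $\sigma_e$ of two cubes, with normal $p'-p$. A finitely supported antisymmetric integer function $\lambda$ on edges defines the current $R_\lambda$ with multiplicity $\lambda(e)$ on $\sigma_e$.

Call $e$ a *wall* if $\lambda(e)\ne0$, and *open* otherwise. For $a:\mathbb Z^3\to\mathbb R$ put $\delta a(e)=a(p')-a(p)$. A *cut* of $a$ is an open edge with $\delta a\ne0$. A *match* of $a$ is a wall with $|\lambda+\delta a|<1/2$.

**Lemma 9.** *For each large $s\in4\mathbb N$ there is $\lambda$, supported in $[-2s,2s]^3$, such that:*

1. *$\mathbf M(\partial R_\lambda)\le Cs^3$ and $\sum_e|\lambda(e)|\ge cs^7$;*
2. *the open edges connect all of $\mathbb Z^3$;*
3. *every $a$ has at most $C$ times as many matches as cuts.*

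*Proof.* Call $((x,y,0),(x,y,1))$ a *film edge* if $1\le x\le s$ and $0\le y\le s$. Let $\omega$ be the antisymmetric function that equals $1$ on these upward edges and vanishes on non-film edges.

Define a lattice path $P=(p_0,\dots,p_n)$ as follows. In the plane $y=0$, with coordinates $(x,z)$, follow the spiral
$$(k,-k)\to(k,k)\to(-k,k)\to(-k,-k-2)\to(k+2,-k-2),\qquad k=2,4,\dots,s-2,$$
and then $(s,-s)\to(s,s)$. Move to the plane $y=2$ and return along
$$(s,s)\to(0,s)\to(0,-2)\to(2,-2).$$
Move to $y=4$ and repeat. Stop at the end of the spiral in the plane $y=s$.

This is a simple path along the edges of the coarser lattice $2\mathbb Z^3$, with $n\le Cs^3$. Two of its vertices are adjacent only if they are consecutive. Each film edge is either disjoint from $P$ or traversed upward by $P$.

Let $n_i$ be the number of film edges traversed before reaching $p_i$. Put $f(p_i)=i+s^2n_i$, and $f=0$ off $P$. Define
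$$\lambda=0\ \text{ on the edges of }P,\qquad\lambda=s^2\omega-\delta f\ \text{ on all other edges}.$$
There are two kinds of walls. Film edges off $P$ have $\lambda=s^2$. *Side edges* $(p_i,p')$ with $i\ge1$ and $p'\notin P$ have $\lambda=f(p_i)$.

*Proof of 1.* Along $P$ we have $s^2\omega-\delta f=-1$. Since $R_{\delta f}$ is a cycle,
$$\mathbf M(\partial R_\lambda)\le s^2\,\mathbf M(\partial R_\omega)+4n\le Cs^3 .$$
At least $cs^3$ vertices of $P$ have $y\ge s/2$, and these have $n_i\ge cs^2$. So $\sum|\lambda|\ge cs^7$.

*Proof of 2.* Let $O=\mathbb Z^3\setminus P$. It contains the grid $O'$ of points with at least two odd coordinates. Each point of $O$ reaches $O'$ by at most two horizontal steps within $O$. Therefore:

$(*)$ Two points of $O$ at distance at most $3$ are joined in $O$ by a path of length at most $C$. If they have the same height, the path can be chosen without film edges.

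For odd $x'>0$ and odd $y'$, the square loop $\{\max(|x|,|z|)=x',\ y=y'\}$ lies in $O'$ and contains at most one film edge. These loops are pairwise disjoint. Using $(*)$ and a loop passing nearby, join the endpoints of each film edge in $O$ by a path of open edges. Each edge lies on at most $C$ of these paths.

It follows that open edges connect $O$. They also connect $P$, and they join $p_0$ to $O$.

*Proof of 3.* Suppose that $a$ has $\kappa$ cuts. If $\kappa=0$, then $a$ is constant and has no matches. Let $1\le\kappa<\infty$.

By the paths just constructed, at most $C\kappa$ edges within $O$ have $\delta a\ne0$. This bounds the number of matches among film edges.

Call $i$ *bad* if some edge within $O$ or within $P$, at distance at most $C$ from $p_i$, has $\delta a\ne0$. There are at most $C\kappa$ bad indices. On an interval of indices that are not bad, $(*)$ shows that $\delta a$ has the same value on all side edges. The integers $f(p_i)$ are distinct, so at most one index in the interval has matches. Hence there are at most $C\kappa$ matches in all. ∎

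### 6.2. Forcing the walls

Let $\Sigma$ be the union of the closed faces corresponding to walls, and let $n_\Sigma\le Cs^3$ be their number. Orient each such face $\sigma$ by a normal $\nu$, and put $d_\sigma=\operatorname{dist}(\cdot,\partial\sigma)$ on $\sigma$.

For $2\le j\le\lceil4\log_2s\rceil$, tile $\{2^{-j}\le d_\sigma\le2^{1-j}\}$ by squares $S$ of side $\ell_S=2^{-j}$. The uncovered part of $\sigma$ has area at most $4s^{-4}$. Divide each $S$ into $H$ congruent parallel strips, and give them the multiplicities $1,\dots,H$.

Let $R$ be the sum of $3HR_\lambda$ and all these strips, and put $Z_s=\partial R$.

**Proposition 10.** *There is an absolute constant $H$ such that, for large $s$, every filling $T$ of $Z_s$ of least size has $\mathbf M(T)\ge cs^7$.*

*Proof.* Until $H$ is fixed, constants do not depend on it.

Write $T=R+Dv$ with $v$ integer-valued, and let $K=\operatorname{spt}T$. The carrier of $T$ is stationary off $\operatorname{spt}Z_s\subset\Sigma$. So $\mathcal H^2(K)=\mathbf S(T)\le n_\Sigma$, and the lower bound in (2) holds for balls missing $\Sigma$.

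Off $K$ we have $Dv=-R$. Thus $v$ is locally constant off $K\cup\Sigma$. At an interior point of a $j$-th strip of $\sigma_e$ that is not in $K$, the jump of $v$ is
$$-(3H\lambda(e)+j). \tag{8}$$

*Step 1: an approximate lower bound over each square.* Let
$$D_S=\{x+t\nu:x\in\operatorname{int}S,\ |t|<\ell_S/10\}.$$
We claim that
$$\mathcal H^2(K\cap D_S)\ge(1-11/H)\,\ell_S^2. \tag{9}$$
We may assume that the left side is at most $\ell_S^2$. Call $x\in S$ a *hole* if its normal segment in $D_S$ misses $K$.

Let $\Pi$ be a plane perpendicular to the direction of the strips, and suppose that it contains holes in $b$ different strips. Choose one hole in each. By (8), for two consecutive chosen holes, the values of $v$ differ on the upper halves of their normal segments or on the lower halves. Every segment parallel to $S$ that joins those two halves meets $K$. Hence
$$\mathcal H^1(K\cap D_S\cap\Pi)\ge(b-1)\ell_S/10 .$$
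The holes in $\Pi$ therefore have total length at most
$$b\ell_S/H\le\big(\ell_S+10\,\mathcal H^1(K\cap D_S\cap\Pi)\big)/H .$$
Integrating over $\Pi$ shows that the holes have area at most $11\ell_S^2/H$. Projection onto $S$ gives (9).

*Step 2: the cost of leaving the walls.* Let $r(z)=\min(1,\operatorname{dist}(z,\Sigma))$. Let $\rho(z)\le1/\sqrt2$ be the distance from $z$ to the 1-skeleton of the cubical tiling. For wall faces $\sigma$, the octahedra
$$\{x+t\nu:x\in\sigma,\ |t|\le d_\sigma(x)\}$$
have disjoint interiors. On them, $r=|t|$ and $\rho=(d_\sigma(x)^2+t^2)^{1/2}$.

Let $K'=\{z\in K:r(z)>\rho(z)/3\}$. Choose a maximal disjoint family of balls $B^i=B_{r_i/10}(z_i)$ with $z_i\in K'$ and $r_i=r(z_i)$. Put $\beta=\sum r_i^2$. Then
$$\mathcal H^2\Big(K\cap\bigcup_iB^i\Big)\ge\frac{\pi}{100}\,\beta. \tag{10}$$
Since $r$ and $\rho$ are 1-Lipschitz, every $z\in K'\cup\bigcup_iB^i$ satisfies
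$$r(z)>\rho(z)/4,\qquad\text{and for some }i,\quad r(z)\le2r_i\ \text{ and }\ |z-z_i|\le r_i. \tag{11}$$
In particular the balls $B^i$ miss all the boxes $D_S$, where $r\le\rho/10$.

For $p\in\mathbb Z^3$, set $a(p)=v(p)/(3H)$ if $p\notin K$, and $a(p)=0$ otherwise. If $(p,p')$ is a cut of $a$, then the segment $[p,p']$ meets $K$, and $r\ge1/2$ on this segment. By (11), the segment is within distance $1$ of some $z_i$ with $r_i\ge1/4$. So $a$ has at most $C\beta$ cuts. By Lemma 9 it has at most $C\beta$ matches.

*Step 3: an exact lower bound away from these balls.* Call $S$ *shadowed* if $S\subset B_{20r_i}(z_i)$ for some $i$. The shadowed squares have total area at most $C\beta$.

Let $S\subset\sigma=\sigma_e$ be unshadowed and let $x\in\operatorname{int}S$. Let $\pi_x$ be the normal segment between the points $x\pm d_\sigma(x)\nu$, continued by two straight segments to the centres of the two adjacent cubes. These two slanted segments lie on the boundary of the octahedron.

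Every $z\in\pi_x$ satisfies $\rho(z)\ge\ell_S$ and $|z-x|\le2r(z)$. If such a $z$ satisfied (11), we would have $\ell_S\le8r_i$ and $|x-z_i|\le5r_i$, so $S$ would be shadowed. Hence $\pi_x$ misses $K'$ and every $B^i$.

On the slanted segments $r=\rho/\sqrt2$, so they miss $K$. If the normal segment also misses $K$, and $x$ is inside the $j$-th strip, then (8) gives
$$\lambda(e)+\delta a(e)=-j/(3H).$$
This determines $j$ and makes $e$ a match.

Consider the column
$$D_S'=\{x+t\nu:x\in\operatorname{int}S,\ |t|<d_\sigma(x)\}.$$
It misses every $B^i$. By projection, $\mathcal H^2(K\cap D_S')$ is at least $\ell_S^2$ if $e$ is not a match, and at least $(1-1/H)\ell_S^2$ if it is.

*Step 4: conclusion.* The balls $B^i$, the boxes of the shadowed squares and the columns of the unshadowed squares are pairwise disjoint. Adding (9), (10) and the bounds of Step 3 gives
$$n_\Sigma\ge\mathcal H^2(K)\ge n_\Sigma(1-4s^{-4})-\frac CH\,\beta+\frac\pi{100}\,\beta .$$
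Fix $H$ with $C/H\le\pi/200$. Then $\beta\le C/s$, so for large $s$ every $r_i$ is less than $1/8$.

A point of $K$ with $r\ge1/4$ would lie in $K'$ and contradict (11). Thus $a$ has no cuts. By Lemma 9, $v$ equals the same constant on all the balls $B_{1/4}(p)$, $p\in\mathbb Z^3$.

For a wall $e=(p,p')$, let $U_e$ be the open cylinder with axis $[p,p']$ and radius $1/8$. The function $v$ has the same value near both ends, so $\nu\cdot Dv(U_e)=0$. Therefore
$$\|T\|(U_e)\ge|\nu\cdot R(U_e)|\ge\frac\pi{64}\big(3H|\lambda(e)|-H\big).$$
The cylinders have bounded overlap, so $\mathbf M(T)\ge c\sum|\lambda(e)|\ge cs^7$. ∎

With $H$ fixed, $\mathbf M(Z_s)\le Cs^3\log s$. The support of $Z_s$ lies in a connected polygonal graph of length at most $Cs^3\log s$: take the cube edges in $[-3s,3s]^3$, the boundaries of the strips, and a diagonal of each wall face. Add every edge of this graph to $Z_s$ once in each direction and take an Euler circuit. This represents $Z_s$ by a single closed polygonal path of length at most $Cs^3\log s$.

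### 6.3. Proof of Theorem B

Let $\mathbf s(Z)$ be the infimum of the sizes of the fillings of $Z$. Call $Z$ *$M$-heavy* if, for some $\varepsilon>0$, every filling of size less than $\mathbf s(Z)+\varepsilon$ has mass greater than $M$. We need two observations.

**(i)** If every least-size filling of a polygonal cycle has mass greater than $M$, then the cycle is $M$-heavy. Otherwise there is a minimizing sequence with mass at most $M$. Federer–Fleming compactness and the lower semicontinuity of size [Al] then give a minimizer with mass at most $M$.

**(ii)** If $Z$ is $M$-heavy with constant $\varepsilon$, and $Q$ is an integral current with $\mathbf M(Q)<\min(1,\varepsilon/3)$, then $Z+\partial Q$ is $(M-1)$-heavy. This follows by subtracting $Q$ from fillings, since $\mathbf S(Q)\le\mathbf M(Q)$.

We write $[\gamma]$ for the current of a closed curve $\gamma:S^1\to\mathbb R^3$.

**Lemma 11.** *Let $\gamma$ be a simple closed polygon and let $M,\eta>0$. There is a simple closed polygon $\gamma'$ such that $[\gamma']$ is $M$-heavy and*
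$$\|\gamma'-\gamma\|_\infty<\eta,\qquad\operatorname{length}\gamma'<\operatorname{length}\gamma+\eta,\qquad[\gamma']-[\gamma]=\partial Q\ \text{ with }\mathbf M(Q)<\eta .$$

*Proof.* Let $D$ be a closed ball that contains $\gamma$ and has a point $x_0$ of $\gamma$ on its boundary. Fix $b>0$ much smaller than $\eta$. Let $p$ be the point on the outer normal at $x_0$ at distance $4b$ from $D$.

Let $Z'$ be the image of $Z_s$ under $x\mapsto p+s^{-13/4}x$. As $s\to\infty$, the path representing $Z'$ shrinks to $p$ and its length tends to zero. The cone $Q'$ over $Z'$ from $p$ has mass tending to zero. By Proposition 10, the least-size fillings of $Z'$ have mass at least $cs^{1/2}$.

Let $T$ be a least-size filling of $[\gamma]+Z'$. Then $T-Q'$ fills $[\gamma]$ and has size at most $\mathbf s([\gamma])+2\mathbf M(Q')$. The nearest-point projection onto $D$ is 1-Lipschitz and fixes $\gamma$. On $B_{3b}(p)$ its derivative has norm at most some $\vartheta<1$, independent of $s$. Projecting $T-Q'$ gives
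$$(1-\vartheta^2)\,\mathbf S\big((T-Q')\llcorner B_{3b}(p)\big)\le2\mathbf M(Q').$$
So $\mathbf S(T\llcorner B_{3b}(p))<\pi b^2$ for large $s$. By the lower bound in (2), $\operatorname{spt}T$ misses $\partial B_{2b}(p)$.

Hence $T\llcorner B_{2b}(p)$ is a filling of $Z'$, and it has least size because $T$ does. Thus $\mathbf M(T)\ge cs^{1/2}$. By (i), $[\gamma]+Z'$ is $(M+1)$-heavy for large $s$.

Now insert an excursion into $\gamma$ at $x_0$, changing the parametrization only near $x_0$. Go along a segment to the path representing $Z'$, traverse that path, and return along the segment. The resulting polygon has current $[\gamma]+Z'$. A small generic displacement of its vertices makes it simple and changes its current by the boundary of a current of arbitrarily small mass. Observation (ii) finishes the proof. ∎

Start from a triangle and apply Lemma 11 repeatedly. This gives simple polygons $\gamma_j$ such that $[\gamma_j]$ is $j$-heavy, with constants $\varepsilon_j$. Let $\eta_j$ and $Q_j$ be the parameter and the current in the step that produces $\gamma_j$. Choose the $\eta_j$ inductively so small that, for every $j$,
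$$\sum_{i>j}\eta_i<\min\Big(1,\ \frac{\varepsilon_j}3,\ \frac13\min_{|t-t'|\ge1/j}|\gamma_j(t)-\gamma_j(t')|\Big).$$

Then $\gamma_j$ converges uniformly to an injective closed curve $\gamma$. The lengths are bounded, so $\gamma$ has finite length and $[\gamma_j]\to[\gamma]$. Consequently
$$[\gamma]=[\gamma_j]+\partial\sum_{i>j}Q_i .$$
By (ii), $[\gamma]$ is $(j-1)$-heavy for every $j$. So the mass tends to infinity along every size-minimizing sequence, and no filling has least size. ∎
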